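\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\G{{\mathbb G}}
\def\O{{\mathcal O}}
\def\A{{\mathcal A}}
\def\Qb{\overline{\mathbb Q}}
\def\lf{\lfloor}
\def\rf{\rfloor}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Algebraic independence of values of Hecke--Mahler series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J85, 11J87, 37E05}

\begin{abstract}
Consider finitely many values taken at algebraic points by Hecke--Mahler series in one or two variables, with arbitrary irrational slopes and arbitrary intercepts. We prove that all the algebraic relations between these numbers follow from linear ones. For the series $\sum\lf k\theta\rf z^k$ we also determine the linear relations. In particular, its values at distinct non-zero algebraic points are algebraically independent for every irrational $\theta$, as Masser proved for quadratic $\theta$. We deduce results of algebraic independence for the parameters and the limit sets of $2$-interval piecewise affine maps.
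\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}
Let $\theta$ be an irrational real number, the slope, and let $\rho$ be a real number, the intercept. For non-zero complex numbers $\alpha,\beta$ with $|\alpha||\beta|^\theta<1$, put
$$
\sigma(\theta,\rho;\alpha,\beta)=\sum_{k\ge0}\big(\lf(k+1)\theta+\rho\rf-\lf k\theta+\rho\rf\big)\,\alpha^k\beta^{\lf k\theta+\rho\rf}.
$$
When $\alpha$ and $\beta$ are algebraic, we call this number a Hecke--Mahler value. For $0<|z|<1$, put
$$
H_\theta(z)=\sum_{k\ge1}\lf k\theta\rf z^k=\frac{z}{1-z}\,\sigma(\theta,0;z,1).
$$
\end{definition}

For $\beta=1$ the coefficients form a Sturmian word, so that $\sigma$ is a Sturmian number in base $1/\alpha$. For $\rho=0$ and $0<\theta<1$, one recovers the double series $\sum_k\sum_{1\le l\le k\theta}\alpha^k\beta^l$ up to an elementary factor \cite[Lemma 2.1]{LN}.

The transcendence of these numbers is well understood. It is due to Mahler \cite{Mah} for quadratic slopes, to Loxton and van der Poorten \cite{LvdP} for all irrational slopes, and to Bugeaud and Laurent \cite{BL} and Luca, Ouaknine and Worrell \cite{LOW1,LOW2} for general intercepts. The papers \cite{BKLN,LOW1,LOW2} also prove the linear independence of Sturmian numbers with a common slope. Transcendence results for wider classes of words can be found in \cite{Ng,SS}.

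Much less is known about algebraic independence. Masser \cite{Mas} proved that, for quadratic $\theta$, the values of $H_\theta$ at distinct non-zero algebraic points are algebraically independent. Pellarin \cite{Pe} studied the series in two variables, and Adamczewski and Faverjon \cite{AF} combined slopes from different quadratic fields. These works rest on the Mahler functional equation, which is available only for quadratic slopes. At the other extreme, unbounded partial quotients allow arguments of Liouville type, see Nishioka \cite{Ni}. To our knowledge, it has remained open whether Masser's theorem holds for every irrational slope. We show that it does, and our main result allows the slopes, the intercepts and the points to vary together.

\begin{theorem}\label{thm1}
Let $\xi_1,\dots,\xi_r$ be Hecke--Mahler values. If $1,\xi_1,\dots,\xi_r$ are linearly independent over $\Qb$, then $\xi_1,\dots,\xi_r$ are algebraically independent.
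\end{theorem}

Equivalently, the ideal of the algebraic relations between any finite family of Hecke--Mahler values is generated by polynomials of degree one.

Linear relations do occur, for instance $H_\theta(z)+H_\theta(-z)=2H_{2\theta}(z^2)$. For the series $H_\theta$ they all come from such identities between functions. Say that two algebraic numbers of the punctured unit disc are \emph{related} if a positive power of one equals a positive power of the other. Finitely many related numbers can be written as
\begin{equation}\label{base}
\alpha_i=\zeta_i\,\alpha^{e_i},
\end{equation}
where $\alpha$ is algebraic with $0<|\alpha|<1$, the $\zeta_i$ are roots of unity and the $e_i$ are positive integers.

\begin{theorem}\label{thm2}
Let $\theta_1,\dots,\theta_r$ be irrational, and let $c_i,\alpha_i$ be algebraic with $0<|\alpha_i|<1$. The number $\sum c_iH_{\theta_i}(\alpha_i)$ is algebraic if, and only if, for each class of related points, written in the form \eqref{base}, the sum of the series $c_iH_{\theta_i}(\zeta_iz^{e_i})$ over that class is a rational function of $z$.
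\end{theorem}

We obtain the following explicit families.

\begin{theorem}\label{thm3}
Each of the following families is algebraically independent.
\\
(i) For a fixed irrational $\theta$, the numbers $H_\theta(\alpha)$, where $\alpha$ runs through the algebraic numbers with $0<|\alpha|<1$.
\\
(ii) For a fixed algebraic $\alpha$ with $0<|\alpha|<1$, the numbers $H_\theta(\alpha)$, where $\theta$ runs through the irrational numbers of $(0,1/2)$.
\\
(iii) For a fixed algebraic $\alpha$ with $0<|\alpha|<1$, any numbers $\sigma(\theta_i,\rho_i;\alpha,1)$ such that, for $i\ne j$, either $1,\theta_i,\theta_j$ are linearly independent over $\Q$, or $\theta_i=\theta_j$ and $\rho_i-\rho_j\notin\Z+\Z\theta_i$.
\end{theorem}

The range of $\theta$ in (ii) cannot be enlarged, because $H_{\theta+1}-H_\theta$ and $H_\theta+H_{-\theta}$ are rational functions.

These results apply to the maps $f=f_{\lambda,\mu,\delta}$ of $[0,1)$ studied by Laurent and Nogueira \cite{LN}. Here $0<\lambda<1$, $\mu>0$, and $f(x)$ equals $\lambda x+\delta$ when this number is less than $1$, and $\mu(\lambda x+\delta-1)$ otherwise. By \cite[Theorem 1]{LN}, an irrational $\theta\in(0,1)$ with $\lambda\mu^\theta<1$ is the rotation number of $f$ for exactly one parameter, namely
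\begin{equation}\label{delta}
\delta(\lambda,\mu,\theta)=\frac{(1-\lambda)(1+\mu\sigma)}{1+(\mu-1)\sigma},\qquad \sigma=\sigma(\theta,0;\lambda,\mu).
\end{equation}

\begin{corollary}
Let $\lambda$ and $\mu$ be algebraic.
\\
(i) If $\lambda$ and $\mu$ are multiplicatively independent, the numbers $\delta(\lambda,\mu,\theta)$ are algebraically independent as $\theta$ varies. If $\mu=1$, the same holds in the range $0<\theta<1/2$.
\\
(ii) Let $\mu=1$ and $\delta=\delta(\lambda,1,\theta)$. If $0,x_1,\dots,x_r$ lie on distinct two-sided orbits of the limit set $\bigcap_kf^k([0,1))$, then $\delta,x_1,\dots,x_r$ are algebraically independent.
\end{corollary}

The transcendence of each $x_i$ was proved in \cite{BKLN} when $1/\lambda$ is an integer, and in \cite{LOW2} in general.

Our first step can be interpreted through the conjugation $\phi$ of \cite{LN}. It expresses $\sigma$ as a function of the intercept which varies only by jumps, and these jumps are monomials in $\alpha$ and $\beta$ up to a constant factor \cite[Proposition 5]{LN}. A small change of the intercept crosses few of the large jumps. It follows that, at every scale, a binomial multiple of $\sigma$ is an $S$-integer of small height plus a thin series of $S$-units. This is also the property through which the Subspace Theorem enters in \cite{BKLN,LOW1,LOW2}. It does not survive multiplication, since a polynomial in such expansions has too many terms which are not $S$-units. The new point is to expand a polynomial of degree $d$ at $d$ widely separated scales, so that the total height of the non-unit factors stays small. We then compare the terms of degree $d-1$, as Kubota \cite{Ku} does for functional equations. The method is ineffective, and we do not determine all the linear relations when $\beta\ne1$.

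Section 2 contains the Diophantine tool, a theorem of Evertse. In Section 3 we isolate the property of Hecke--Mahler values that we need and construct the expansion at several scales. Section 4 draws a lower bound from it, and Theorem \ref{thm1} is proved in Section 5. Linear relations are studied in Sections 6 and 7, first for different bases and then for a common base. Section 8 contains the proofs of the remaining statements.

\section{Sums of $S$-units}

Let $K\subset\C$ be a number field of degree $D$, and let $S$ be a finite set of places containing the archimedean ones. We write $\O_S$ for the ring of $S$-integers and $U$ for its group of units. We freely enlarge $K$ and $S$, so that any given finite set of non-zero algebraic numbers lies in $U$.

The absolute values $|\cdot|_v$ are normalized so that the product formula holds and $h(x)=\sum_v\log\max(1,|x|_v)$ is the absolute logarithmic height. Without an index, $|x|$ is the complex modulus. Besides the usual inequalities for the height of a sum and of a product, we use
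\begin{equation}\label{liou}
|x|\ge e^{-Dh(x)}\qquad(x\in K^\times)
\end{equation}
and
\begin{equation}\label{hsum}
h(x_1+\dots+x_n)\le |S|\max_jh(x_j)+\log n\qquad(x_1,\dots,x_n\in\O_S).
\end{equation}

The following consequence of the Subspace Theorem is due to Evertse \cite[Theorem 2]{Ev}. We quote it in the form of \cite[Proposition 6.2.1]{EG}.

\begin{theorem}\label{evertse}
Let $n\ge1$ and $\varepsilon>0$. There is a constant $c>0$ such that, for every $T\subset S$ and all $x_1,\dots,x_n\in\O_S$ with no vanishing non-empty subsum,
$$
\prod_{v\in T}|x_1+\dots+x_n|_v\ \prod_{j=1}^n\prod_{v\in S}|x_j|_v\ \ge\ c\,\prod_{v\in T}\max_j|x_j|_v\ \Big(\prod_{v\in S}\max_j|x_j|_v\Big)^{-\varepsilon}.
$$
\end{theorem}

\begin{lemma}\label{split}
Let $s\ge1$ and $\varepsilon>0$. There is a constant $c>0$ with the following property. Let $x_j=y_j\gamma_j$ for $1\le j\le s$, where $y_j\in\O_S$ and $\gamma_j\in U\cup\{0\}$. Put
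$$
\Lambda=\sum_jh(y_j),\qquad B=\max_jh(x_j).
$$
Then the non-zero terms can be distributed into disjoint \emph{blocks} and a \emph{remainder} so that:
\\
(i) each block has sum zero, and $h(x/x')\le2\Lambda+c$ for any two terms $x,x'$ of a block;
\\
(ii) each term $x$ of the remainder satisfies $|x|\le|x_1+\dots+x_s|\,e^{D(\Lambda+\varepsilon B+c)}$.
\end{lemma}

\begin{proof}
Remove minimal vanishing subsums as long as there are any. These are the blocks, and what is left has no vanishing subsum. The product formula gives $\prod_{v\in S}|x_j|_v\le e^{h(y_j)}$. Assertion (ii) is Theorem \ref{evertse} for the remainder, with $\varepsilon/|S|$ in place of $\varepsilon$ and with $T$ reduced to the place of the embedding $K\subset\C$.

Let $x_1,\dots,x_n$ be a block. The terms $x_2,\dots,x_n$ have no vanishing subsum and add up to $-x_1$. Theorem \ref{evertse} with $T=S$ and $\varepsilon=1/2$ gives
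$$
\sum_{v\in S}\log\max_{2\le j\le n}|x_j|_v\le2\Lambda+O(1).
$$
Including $x_1$ in the maxima adds at most $\log n$. Since the $x_j$ are $S$-integers, the resulting sum bounds the height of the projective point $(x_1:\dots:x_n)$, and hence that of every ratio.
\end{proof}

\begin{lemma}\label{crit}
Let $\xi\in\C$ and $C>0$. Assume that for every large integer $N$ there is $x_N\in K$ with $h(x_N)\le CN$ and $|\xi-x_N|\le e^{-3DCN}$. Then $\xi\in K$.
\end{lemma}

\begin{proof}
The difference $x_{N+1}-x_N$ has height at most $C(2N+1)+\log2$ and modulus at most $2e^{-3DCN}$. By \eqref{liou} it vanishes for large $N$.
\end{proof}

\section{Admissible numbers}

We work with functions of a real variable $N$, the scale. They are defined for large $N$, and inequalities between them are meant to hold for large $N$.

\begin{definition}
A function is \emph{negligible} if it is $O(e^{-LN})$ for every $L$. A \emph{unit function} is a bounded function $\gamma$ with values in $U\cup\{0\}$ and with $h(\gamma)=O(N)$. A function $A$ is \emph{sparse} if there is a constant $C$ such that, for every $L\ge1$,
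$$
A=\gamma_1+\dots+\gamma_s+O(e^{-LN})
$$
with unit functions satisfying $h(\gamma_j)\le CLN$. The number $s$ may depend on $L$, but not on $N$.
\end{definition}

Sparse functions are bounded, and they form a ring $\A$ which contains the unit functions. Notice that if $A$ is sparse with constant $C$ and $0<\eta\le1$, then $N\mapsto A(\eta N)$ is sparse \emph{with the same constant} $C$. To see this, apply the definition with $L/\eta$.

\begin{definition}
A complex number $\xi$ is \emph{admissible} if, for some $K$ and $S$, there are functions $Q$ and $y$ with values in $\O_S$ and height $O(N)$, such that $\liminf|Q|>0$ and such that $Q$ and $Q\xi-y$ are sparse.
\end{definition}

\begin{lemma}\label{HM}
Every Hecke--Mahler value is admissible.
\end{lemma}

\begin{proof}
We may assume that $\alpha,\beta\in U$. Put $\tau=|\alpha||\beta|^\theta<1$ and
$$
p_k=\lf k\theta+\rho\rf,\qquad t_k=(p_{k+1}-p_k)\,\alpha^k\beta^{p_k}.
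$$
Then $t_k$ is the sum of a bounded number of $S$-units of height $O(k+1)$ and modulus $O(\tau^k)$.

Let $p/q$ be the convergent of $\theta$ such that $q\le N<q'$, where $q'$ is the next denominator. Put $w=\alpha^q\beta^p$. This is a unit function which tends to $0$, and
\begin{equation}\label{echo}
(1-w)\,\sigma=\sum_{0\le k<q}t_k+\sum_{k\ge0}(t_{k+q}-wt_k).
\end{equation}
Call $k$ exceptional if $p_{k+q}\ne p_k+p$. This means that $k\theta+\rho$ lies, modulo $1$, in a certain half-open interval of length $|q\theta-p|$. By the law of best approximation, two exceptional integers differ by at least $q'>N$. Now $t_{k+q}=wt_k$ unless $k$ or $k+1$ is exceptional. Therefore, for every $L\ge1$, the last sum in \eqref{echo} has at most $2(L+2)$ non-zero terms with $k\le LN$, and the terms with $k>LN$ contribute $O(\tau^{LN})$. That sum is thus sparse. The first sum is an $S$-integer of height $O(N)$, by \eqref{hsum}. We take $Q=1-w$.
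\end{proof}

Until the end of Section 5, we fix a vector $\xi=(\xi_1,\dots,\xi_r)$ of admissible numbers. Multiplying the corresponding functions $Q$, we get a single function $Q$ and vectors $y$, $G$ such that
$$
Q\xi=y+G,
$$
where $Q$ and $y$ are as in Definition 3 and the coordinates of $G$ are sparse. We use multi-indices $\nu$, and denote by $\A[\xi]_{<e}$ the set of the sums $\sum_{|\nu|<e}A_\nu\xi^\nu$ with $A_\nu\in\A$.

Let $R$ be a polynomial of degree at most $e$ with coefficients in $U\cup\{0\}$. Define $Y$ and $A_\nu$ by
$$
Y=Q^eR(y/Q),\qquad Q^e\big(R(X)-R(X-G/Q)\big)=\sum_{|\nu|<\deg R}A_\nu X^\nu .
$$
Then $Y$ has values in $\O_S$ and height $O(N)$. The $A_\nu$ are polynomials in $Q$ and $G$, hence sparse. Since $y/Q=\xi-G/Q$, we have
\begin{equation}\label{taylor}
Q^eR(\xi)=Y+\sum_{|\nu|<\deg R}A_\nu\,\xi^\nu .
\end{equation}
We now iterate this identity, passing at each step to a much smaller scale.

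\begin{lemma}\label{nest}
For every $e\ge0$ there is a constant $C_e$ with the following property. For every $\kappa>0$ there is a sparse function $P$ with values in $\O_S$, with $\liminf|P|>0$ and $h(P)\le\kappa N$, such that each monomial of degree $|\nu|\le e$ has a decomposition
$$
P\,\xi^\nu=\sum_{k=0}^sy_k\gamma_k+O(e^{-N})
$$
in which:
\\
(i) the $\gamma_k$ are unit functions with $h(\gamma_k)\le C_eN$, and $\gamma_0=1$;
\\
(ii) the $y_k$ have values in $\O_S$, and $\sum_kh(y_k)\le\kappa N$;
\\
(iii) the functions $y_0-P\xi^\nu$ and $y_1,\dots,y_s$ belong to $\A[\xi]_{<|\nu|}$.
\end{lemma}

\begin{proof}
We use induction on $e$. For $e=0$, take $P=y_0=1$ and $s=0$.

Let $e\ge1$. Apply \eqref{taylor} to $R=X^\nu$, evaluate all the functions at $\eta N$, and expand the sparse coefficients up to $O(e^{-N})$. There is a constant $C$, independent of $\eta\in(0,1]$, such that $h(Q^e)\le C\eta N$, $h(Y)\le C\eta N$ and
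$$
Q^e\xi^\nu=Y+\sum_j\gamma'_j\,\xi^{\nu_j}+O(e^{-N}),\qquad|\nu_j|<|\nu|,
$$
with unit functions satisfying $h(\gamma'_j)\le CN$. Fix $\eta$ so that $C\eta\le\kappa/2$. Then let $t$ be a bound for the number of indices $j$, valid for all $\nu$.

Apply the lemma to $e-1$ with $\kappa'=\kappa/(2t+2)$, and call $P'$ the resulting function. Multiply the last display by $P'$ and replace each $P'\xi^{\nu_j}$ by its decomposition. We obtain a decomposition of $P\xi^\nu$ with
$$
P=P'Q^e,\qquad y_0=P'Y,\qquad C_e=C+C_{e-1}.
$$
The sum of the heights in (ii) is at most $C\eta N+(t+1)\kappa'N\le\kappa N$, and likewise $h(P)\le\kappa N$. Property (iii) follows from \eqref{taylor} for $y_0$, and from the induction hypothesis for the other terms.
\end{proof}

\section{A lower bound}

We show that a sum of $S$-units with coefficients in $K[\xi]$ is subject to the same lower bound as a sum with algebraic coefficients.

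\begin{proposition}\label{lower}
Let $\psi_1,\dots,\psi_s$ be non-zero elements of $K[\xi]$. Let $N_n\to\infty$, and let $\gamma_{1,n},\dots,\gamma_{s,n}$ be $S$-units of height $O(N_n)$ such that $h(\gamma_{i,n}/\gamma_{j,n})\to\infty$ for $i\ne j$. Then, for every $\varepsilon>0$ and all large $n$,
$$
\Big|\sum_j\psi_j\gamma_{j,n}\Big|\ge e^{-\varepsilon N_n}\max_j|\gamma_{j,n}| .
$$
\end{proposition}

\begin{proof}
We use induction on $s$, the case $s=1$ being clear. Let $s\ge2$ and assume that the inequality fails along a subsequence. We drop the index $n$. After a further extraction, a renumbering and a division, we may assume that $\gamma_1=1$ and $|\gamma_j|\le1$ for all $j$. Put $B=\max_jh(\gamma_j)$. Then $B\to\infty$ and $B=O(N_n)$, so that
$$
\Big|\sum_j\psi_j\gamma_j\Big|\le e^{-\varepsilon'B}
$$
for some $\varepsilon'>0$. We may also assume that each ratio $h(\gamma_j)/B$ converges. Let $J$ be the set of the $j$ for which the limit is $0$. It contains $1$ and is a proper subset of $\{1,\dots,s\}$. Let $\delta>0$ be the smallest of the other limits.

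Write the $\psi_j$ as polynomials in $\xi$ of degree at most $e$, with coefficients in $U\cup\{0\}$. Fix $\eta>0$ such that $\eta\le\varepsilon'$ and $(2C_e+3)\eta<\delta$. We apply Lemma \ref{nest} at the scale $N=\eta B$ to all the monomials that occur. Choosing $\kappa$ small enough, we get
$$
P\psi_j=\sum_ky_{jk}\gamma_{jk}+O(e^{-N}),\qquad h(\gamma_{jk})\le(C_e+1)N,\qquad\Lambda=\sum_{j,k}h(y_{jk})\le\frac N{8D}.
$$
The terms $x_{jk}=y_{jk}\gamma_{jk}\gamma_j$ have height $O(N)$, and their sum is $O(e^{-N})$. Distribute them as in Lemma \ref{split}, with a small enough value of the parameter $\varepsilon$ of that lemma. Each term of the remainder is then $O(e^{-N/2})$.

If $x_{jk}$ and $x_{j'k'}$ belong to the same block, then
$$
h(\gamma_j/\gamma_{j'})\le3\Lambda+2(C_e+1)N+O(1)\le(2C_e+3)\eta B
$$
for large $n$. On the other hand, $h(\gamma_j/\gamma_{j'})\ge(\delta-o(1))B$ when $j\in J$ and $j'\notin J$. Hence the terms $x_{jk}$ with $j\in J$ consist of whole blocks and of terms of the remainder. Their sum is $O(e^{-N/2})$, and dividing by $P$ we find
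$$
\sum_{j\in J}\psi_j\gamma_j=O(e^{-\eta B/2}).
$$
This contradicts the induction hypothesis for $J$, applied with $B$ in place of $N_n$.
\end{proof}

\begin{corollary}
Assume that no non-zero polynomial of degree less than $d$ with algebraic coefficients vanishes at $\xi$. Let $A_\nu$, for $|\nu|<d$, be sparse functions such that $\sum A_\nu\xi^\nu$ is negligible. Then every $A_\nu$ is negligible.
\end{corollary}

\begin{proof}
Otherwise there are an index $\nu^*$, a number $L\ge1$ and a sequence $N_n\to\infty$ along which $|A_{\nu^*}|\ge e^{-LN}$. Replace each $A_\nu$ by a sum of unit functions, with an error $O(e^{-2LN})$. The field $K$ has finitely many elements of bounded height. After an extraction, we may thus assume that each of these unit functions vanishes always or never, and that the ratio of two non-zero ones is constant or has a height tending to infinity. Collecting the terms with constant ratios, we can write
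$$
\sum_\nu A_\nu X^\nu=\sum_j\gamma_j\,R_j(X)+O(e^{-2LN})
$$
coefficientwise. Here the $R_j\in K[X]$ are fixed non-zero polynomials of degree less than $d$, and the $\gamma_j$ are as in Proposition \ref{lower}.

The coefficient of $X^{\nu^*}$ shows that $\max|\gamma_j|\gg e^{-LN}$. By assumption $R_j(\xi)\ne0$, so that Proposition \ref{lower} gives $|\sum_j\gamma_jR_j(\xi)|\gg e^{-(L+1/2)N}$. But this sum is $O(e^{-2LN})$.
\end{proof}

\section{Proof of Theorem 1}

In view of Lemma \ref{HM}, it is enough to prove the following statement.

\begin{proposition}\label{general}
If admissible numbers $\xi_1,\dots,\xi_r$ are algebraically dependent, then a non-trivial linear combination of them with algebraic coefficients is algebraic.
\end{proposition}

\begin{proof}
Let $R$ be a non-zero polynomial with algebraic coefficients, of minimal degree $d\ge1$, which vanishes at $\xi$. We may assume that its coefficients lie in $U\cup\{0\}$. Let $R_d$ be its homogeneous part of degree $d$. Choose $\nu^*$ with $|\nu^*|=d-1$ such that the linear form
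$$
\ell(Z)=\hbox{coefficient of $X^{\nu^*}$ in }\sum_iZ_i\frac{\partial R_d}{\partial X_i}(X)
$$
is non-zero. We claim that $\ell(\xi)$ is algebraic.

Identity \eqref{taylor} with $e=d$ reads
\begin{equation}\label{Y}
Y=-\sum_{|\nu|<d}A_\nu\xi^\nu,\qquad\hbox{and}\qquad A_{\nu^*}=Q^{d-1}\ell(G).
\end{equation}
From now on, $Q$, $y$, $G$, $Y$ and the $A_\nu$ are evaluated at $\eta N$, where $\eta>0$ is fixed so small that $h(Y)\le N/(16D)$. Choose unit functions $\gamma'_1,\dots,\gamma'_t$ and indices $\nu_1,\dots,\nu_t$ such that
$$
A_\nu=\sum_{j:\,\nu_j=\nu}\gamma'_j+O(e^{-N})\qquad(|\nu|<d).
$$
Apply Lemma \ref{nest} with $e=d-1$ and $\kappa=1/(16D(t+1))$, and let $\sum_ky_{jk}\gamma_{jk}$ be the decomposition of $P\xi^{\nu_j}$. Then \eqref{Y} gives
$$
PY+\sum_{j,k}y_{jk}\,\gamma_{jk}\gamma'_j=O(e^{-N}),\qquad h(PY)+\sum_{j,k}h(y_{jk})\le\frac N{8D}.
$$

All these terms have height $O(N)$. We apply Lemma \ref{split} with $\varepsilon$ small, so that each term of the remainder is $O(e^{-N/2})$. By \eqref{liou}, either $PY=0$ or $|PY|\ge e^{-N/8}$. In the second case $PY$ belongs to a block. In both cases there are functions $\epsilon_{jk}$ with values in $\{0,1\}$ such that
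\begin{equation}\label{exact}
PY+\sum_{j,k}\epsilon_{jk}\,y_{jk}\,\gamma_{jk}\gamma'_j=0
\end{equation}
holds \emph{exactly} for all large $N$.

The $\epsilon_{jk}$ are unit functions. In \eqref{exact}, replace $Y$ by its value \eqref{Y}, and each $y_{jk}$ by its expression from Lemma \ref{nest}(iii). We obtain a relation $\sum_{|\nu|<d}B_\nu\xi^\nu=0$ with sparse coefficients. Since $|\nu^*|=d-1$, the monomial $\xi^{\nu^*}$ occurs in $y_{jk}$ only when $\nu_j=\nu^*$ and $k=0$, and then with the coefficient $P$. Therefore
$$
B_{\nu^*}=P\,(z-A_{\nu^*}),\qquad\hbox{where}\qquad z=\sum_{j:\,\nu_j=\nu^*}\epsilon_{j0}\,\gamma'_j .
$$
By the minimality of $d$, the corollary of Proposition \ref{lower} applies, and $B_{\nu^*}$ is negligible. So is $Q^{d-1}\ell(G)-z$. As $Q\ell(\xi)=\ell(y)+\ell(G)$, the function
$$
\ell(\xi)-\frac{Q^{d-1}\ell(y)+z}{Q^d}
$$
is negligible too. The fraction lies in $K$ and has height $O(N)$. Lemma \ref{crit} shows that $\ell(\xi)\in K$.
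\end{proof}

Proposition \ref{general} applies to other numbers as well. For instance, if $\liminf n_{k+1}/n_k>1$ and $\alpha$ is algebraic with $0<|\alpha|<1$, then $\sum\alpha^{n_k}$ is admissible with $Q=1$. These are the lacunary series whose transcendence was proved by Corvaja and Zannier \cite{CZ}.

\section{Distinct directions}

For $\gamma\in U$, put $\Log\gamma=(\log|\gamma|_v)_{v\in S}\in\R^S$. Its $\ell^1$-norm is $2h(\gamma)$. To the value $\sigma(\theta,\rho;\alpha,\beta)$ we attach the vector $\Log\alpha+\theta\Log\beta$, which is non-zero because $|\alpha||\beta|^\theta<1$. The half-line spanned by this vector is the \emph{direction} of the value. Since $\Log U$ is a lattice, two values with $\beta=1$ have the same direction exactly when their points $\alpha$ are related.

\begin{proposition}\label{directions}
Let $\sigma_1,\dots,\sigma_r$ be Hecke--Mahler values and let $c_1,\dots,c_r$ be algebraic. If $\sum c_i\sigma_i$ is algebraic, then so is its partial sum over the values having any given direction.
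\end{proposition}

\begin{proof}
We may assume that the $c_i$ lie in $U$ and that their combination $\xi=\sum c_i\sigma_i$ lies in $\O_S$. Let $d_i$ be the vector attached to $\sigma_i$, and let $\tau<1$ be the largest of the numbers $|\alpha_i||\beta_i|^{\theta_i}$. Write \eqref{echo} for each $\sigma_i$, call $y_i$ its first sum, and put
$$
Q=\prod_i(1-w_i),\qquad Q_i=Q/(1-w_i),\qquad x_0=\sum_ic_iQ_iy_i-Q\xi .
$$
Multiply the $i$-th identity by $c_iQ_i$, expand the product, and keep the non-zero differences with $k\le LN$. Adding up, we get
$$
x_0+\sum x=O(\tau^{LN}).
$$
The number of terms $x$ is bounded in terms of $L$. Each of them is an $S$-unit coming from a pair $(i,k)$. There is a constant $C$, independent of $L$, such that
$$
h(x_0)\le CN,\qquad\|\Log x-kd_i\|_1\le CN .
$$

Apply Lemma \ref{split}, with $\Lambda\le CN$. If $L$ is large, each term of the remainder is $O(\tau^{LN/2})$. Within a block, all ratios have height at most $3CN$. If $d_i$ and $d_{i'}$ span different half-lines, then $\|kd_i-k'd_{i'}\|_1\gg\max(k,k')$ for $k,k'\ge0$. Hence there is $L_0$, independent of $L$, with the following property: a block which contains a term coming from $(i,k)$ with $k>L_0N$ contains neither $x_0$ nor a term of another direction.

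Let $I$ be the set of the indices having the given direction. The terms coming from $I$ consist of whole blocks, of terms of the remainder, and of terms with $k\le L_0N$ lying in other blocks. Let $z$ be the sum of the latter. Then
$$
\sum_{i\in I}c_i\sigma_i=\frac1Q\Big(z+\sum_{i\in I}c_iQ_iy_i\Big)+O(\tau^{LN/2}).
$$
By \eqref{hsum}, the first term on the right has height at most $C'N$ for large $N$, where $C'$ does not depend on $L$. We choose $L$ large and apply Lemma \ref{crit}.
\end{proof}

\section{A common base}

Let the points $\alpha_i$ be of the form \eqref{base}, and let the $c_i$ be algebraic. Put $\omega_i=\theta_i/e_i$ and
\begin{equation}\label{digits}
u_n=\sum_{i:\,e_i\mid n}c_i\,\zeta_i^{n/e_i}\big(\lf n\omega_i+\theta_i+\rho_i\rf-\lf n\omega_i+\rho_i\rf\big),\qquad v_n=\sum_{j\ge0}u_{n+j}\,\alpha^j .
\end{equation}
Thus $v_0=\sum_ic_i\,\sigma(\theta_i,\rho_i;\alpha_i,1)$. The digits $u_n$ take finitely many values. Since a Sturmian word has $m+1$ factors of length $m$, the word $(u_n)$ has $O(m^r)$ factors of length $m$, where $r$ is the number of indices $i$.

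\emph{We assume in this section that $v_0$ is algebraic.} The first lemma bounds the tails $v_n$ at all places, in the spirit of Schmidt's work \cite{Sc} on expansions in a Pisot base.

\begin{lemma}\label{tails}
There is an integer $m$ such that $v_n$ depends only on $(u_n,\dots,u_{n+m-1})$.
\end{lemma}

\begin{proof}
We may assume that $\alpha\in U$ and that $v_0$ and the digits lie in $\O_S$. Then
\begin{equation}\label{vn}
v_n=\alpha^{-n}\Big(v_0-\sum_{j<n}u_j\alpha^j\Big)\in\O_S .
\end{equation}

We first show that $\sum u_n\alpha^n$ converges to $v_0$ at every place $w$ such that $|\alpha|_w<1$. Let $q_i\le N$ be the denominator chosen for $\theta_i$ in Lemma \ref{HM}, and write
$$
Q(z)=\prod_i\big(1-(\zeta_iz^{e_i})^{q_i}\big),\qquad Q(z)\sum_nu_nz^n=\sum_ng_nz^n .
$$
The $g_n$ belong to a finite set independent of $N$, which we may assume to lie in $U\cup\{0\}$. By the proof of Lemma \ref{HM}, there is a constant $C$ such that only $O(L)$ of the $g_n$ with $CN\le n\le LN$ are non-zero. The $S$-integer $x_0=\sum_{n<CN}g_n\alpha^n-Q(\alpha)v_0$ has height $O(N)$, and
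$$
x_0+\sum_{CN\le n\le LN}g_n\alpha^n=O(|\alpha|^{LN}).
$$
Fix $L$ large and apply Lemma \ref{split}. Each term of the remainder is $O(|\alpha|^{LN/2})$. Hence the remainder contains no term with $n\le LN/3$, and by \eqref{liou} it does not contain $x_0$. Adding up the blocks, we get an exact identity
$$
Q(\alpha)v_0=\sum_{n\in I}g_n\alpha^n,
$$
where the finite set $I$ contains all $n\le LN/3$. Read it at the place $w$. As $N\to\infty$, we have $Q(\alpha)\to1$, and the right-hand side differs from $Q(\alpha)\sum u_n\alpha^n$ by a quantity tending to $0$. This proves the claim.

It follows that $(v_n)$ is bounded at the places where $|\alpha|_w<1$. By \eqref{vn}, it is also bounded at the places where $|\alpha|_w>1$, and at the finite places where $|\alpha|_w=1$. There remain the complex embeddings $\iota$ with $|\iota\alpha|=1$. Since $v_n=u_n+\alpha v_{n+1}$, the modulus $|\iota v_n|$ changes by $O(1)$ at each step. Let $t_n$ be the number of distinct values among $v_0,\dots,v_n$. Then $|\iota v_j|=O(t_n)$ for $j\le n$, and consequently
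$$
h(v_j)=O(1+\log t_n)\qquad(j\le n).
$$

Two tails which begin with the same $m$ digits differ by $O(|\alpha|^m)$. By \eqref{liou}, two such tails of index at most $n$ are equal as soon as $m\ge C'(1+\log t_n)$, for a suitable constant $C'$. Counting the factors of that length, we find $t_n=O\big((1+\log t_n)^r\big)$. So $t_n$ is bounded, and the tails take finitely many values. It suffices to choose $m$ so large that $O(|\alpha|^m)$ is smaller than the distance between any two of these values.
\end{proof}

The tails are the values, along an orbit of a rotation, of a function analogous to the conjugation $\phi$ of \cite{LN}. Lemma \ref{tails} forces the jumps of this function to cancel. To state this, fix an irrational $\theta$ and let $\mathcal C$ be the set of the indices $i$ with $\omega_i\in\Q\theta+\Q$. After dividing $\theta$ by an integer, we can write
\begin{equation}\label{class}
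\omega_i=a_i\theta+\frac{b_i}M\qquad(i\in\mathcal C),
\end{equation}
where $a_i\ne0$ and $b_i$ are integers. We choose the positive integer $M$ so that $e_i\mid M$ and $\zeta_i^{M/e_i}=1$ for all $i$, whether in $\mathcal C$ or not.

\begin{lemma}\label{jumps}
For all $n\in\Z$ and $t\in\R$, we have
$$
\sum_{(i,j)}\sgn(a_i)\,c_i\,(\alpha_i^{-1}-1)\,\zeta_i^{(n+j)/e_i}\,\alpha^j=0,
$$
where the sum is over the pairs $(i,j)\in\mathcal C\times\Z$ such that
$$
e_i\mid n+j\qquad\hbox{and}\qquad a_i(t+j\theta)+\frac{b_i(n+j)}M+\rho_i\in\Z .
$$
\end{lemma}

\begin{proof}
Each index $i$ occurs in at most one pair, because $\theta$ is irrational. Put $\T=\R/\Z$, and let $\G$ be the closure of the positive multiples of
$$
g=\big(1,\ \theta,\ (\omega_i)_{i\notin\mathcal C}\big)\in\Z/M\Z\times\T\times\T^{r-|\mathcal C|}.
$$
This is a compact group. For a point $p=(n,t,(x_i)_{i\notin\mathcal C})$ of $\G$, set $x_i=a_it+b_in/M$ for $i\in\mathcal C$, and
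$$
u_j(p)=\sum_{i:\,e_i\mid n+j}c_i\,\zeta_i^{(n+j)/e_i}\big(\lf x_i+(j+e_i)\omega_i+\rho_i\rf-\lf x_i+j\omega_i+\rho_i\rf\big).
$$
Then $u_j(kg)=u_{k+j}$ whenever $k$ and $k+j$ are non-negative.

The projection $\G\to\Z/M\Z\times\T$ is onto. Let $\G_0$ be its kernel. For $i\notin\mathcal C$, the character $x_i$ is non-trivial on the identity component of $\G_0$. Otherwise a non-zero multiple of it would factor through the projection, and $\omega_i$ would lie in $\Q\theta+\Q$. Hence almost every point $p$ above the given $(n,t)$ satisfies $x_i+j\omega_i+\rho_i\notin\Z$ for all $i\notin\mathcal C$ and all $j\in\Z$. Fix such a point. Choose a one-parameter subgroup $s\mapsto p_s$ of $\G$ which projects to $s\mapsto(0,s)$, and put
$$
u_j^\pm=\lim_{s\searrow0}u_j(p\pm p_s).
$$

For $j$ in any finite range and for small $s>0$, the functions $u_j$ are constant near $p\pm p_s$. Therefore every finite block of $(u_j^+)$ or of $(u_j^-)$ occurs in the word $(u_k)$. These two sequences coincide for $|j|\ge l$, where $l$ is large. Take occurrences of their blocks $-l-m\le j<l+m$, with $j=0$ at the positions $k^+$ and $k^-$. Lemma \ref{tails} gives
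$$
v_{k^+-l-m}=v_{k^--l-m}\qquad\hbox{and}\qquad v_{k^++l}=v_{k^-+l}.
$$
It follows that $\sum_j(u_j^+-u_j^-)\alpha^j=0$.

The differences $u_j^+-u_j^-$ come from the pairs $(i,j)$ of the statement. For such a pair, the floor of $x_i+j\omega_i+\rho_i$ jumps by $\sgn(a_i)$. This floor occurs in $u_j$ with the coefficient $-c_i\zeta_i^{(n+j)/e_i}$, and in $u_{j-e_i}$ with the coefficient $c_i\zeta_i^{(n+j)/e_i-1}$. Adding these contributions gives the formula.
\end{proof}

\section{Proofs of Theorems 2 and 3}

\subsection{Proof of Theorem 2}
The condition is sufficient, because a rational function with algebraic Taylor coefficients is defined over $\Qb$.

Conversely, assume that $\sum c_iH_{\theta_i}(\alpha_i)$ is algebraic. By Proposition \ref{directions}, we may assume that the points form a single class. Recall that $(\alpha_i^{-1}-1)H_{\theta_i}(\alpha_i)=\sigma(\theta_i,0;\alpha_i,1)$. We apply Lemma \ref{jumps} with $\rho_i=0$ and with the coefficients $c_i/(\alpha_i^{-1}-1)$. If $t$ is rational, only pairs with $j=0$ occur. Thus, for each set $\mathcal C$ as in \eqref{class}, for all $n\in\Z$ and all $t\in\Q$,
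\begin{equation}\label{J}
\sum_{\substack{i\in\mathcal C,\ e_i\mid n\\ a_it+b_in/M\in\Z}}\sgn(a_i)\,c_i\,\zeta_i^{n/e_i}=0 .
\end{equation}
This says that the step function
$$
F_n(t)=\sum_{i\in\mathcal C,\ e_i\mid n}c_i\,\zeta_i^{n/e_i}\Big\lf a_it+\frac{b_in}M\Big\rf
$$
has equal left and right limits everywhere. It is therefore constant on the irrational numbers, and $F_n(n\theta)=F_n(0^+)$ for $n\ge1$.

Now $F_n(n\theta)$ is the coefficient of $z^n$ in $\sum_{i\in\mathcal C}c_iH_{\theta_i}(\zeta_iz^{e_i})$, whereas $F_n(0^+)$ is an affine function of $n$ on each residue class modulo $M$. This series is thus a rational function. Summing over the sets $\mathcal C$ completes the proof.

\subsection{Proof of Theorem 3}
By Theorem \ref{thm1}, it is enough to exclude that a non-empty combination of the given numbers, with non-zero algebraic coefficients $c_i$, is algebraic.

In cases (i) and (ii), Proposition \ref{directions} allows us to assume that the points form a single class, so that \eqref{J} holds. For fixed $n$, regard its left-hand side as a finitely supported function of $t\in\R/\Z$. Multiply by $e^{-2\pi\sqrt{-1}\,at}$ and sum over $t$. For every integer $a\ge1$, we get
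\begin{equation}\label{F}
\sum_{i\in\mathcal C,\ e_i\mid n,\ a_i\mid a}a_i\,c_i\,\zeta_i^{n/e_i}\exp\Big(2\pi\sqrt{-1}\,\frac{a\,b_i\,n}{a_iM}\Big)=0 .
\end{equation}
We take $a=\min_{i\in\mathcal C}|a_i|$, so that only the indices with $|a_i|=a$ remain.

In case (i), all the slopes are equal. Let $E$ be a common multiple of the $e_i$. We can take $a_i=E/e_i$ and $b_i=0$ in \eqref{class}. The remaining indices are those for which $e_i$ has its largest value $e$, and their $\zeta_i$ are distinct because the $\alpha_i$ are. With $n=ek$, relation \eqref{F} gives $\sum_{e_i=e}c_i\zeta_i^k=0$ for all $k$. This is impossible, by Vandermonde's determinant.

In case (ii), we take $e_i=1$ and $\zeta_i=1$. For the remaining indices we have
$$
\sgn(a_i)\,\theta_i=a\theta+\sgn(a_i)\,b_i/M .
$$
The $\theta_i$ are distinct points of $(0,1/2)$, so the numbers $\sgn(a_i)b_i/M$ are distinct modulo $1$. Again \eqref{F}, taken for all $n$, is impossible.

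In case (iii), we take $e_i=1$ and $\zeta_i=1$, and apply Lemma \ref{jumps} with $\theta=\theta_1$ and $t=-\rho_1$. By assumption, $\mathcal C$ consists of the indices with $\theta_i=\theta_1$, and $(1,0)$ is the only pair which occurs. We get $c_1(\alpha^{-1}-1)=0$, a contradiction.

\subsection{Proof of the corollary of Theorem 3}
By \eqref{delta}, the numbers $\delta(\lambda,\mu,\theta)$ and $\sigma(\theta,0;\lambda,\mu)$ generate the same field over $\Qb$.

If $\lambda$ and $\mu$ are multiplicatively independent, the vectors $\Log\lambda+\theta\Log\mu$ have pairwise distinct directions. Each number $\sigma(\theta,0;\lambda,\mu)$ is transcendental by the theorem of Loxton and van der Poorten \cite{LvdP}, see \cite[Lemma 2.1 and Theorem 4]{LN}. By Proposition \ref{directions}, no non-trivial linear combination of these numbers is algebraic, and Theorem \ref{thm1} applies. For $\mu=1$, we use Theorem \ref{thm3}(ii). This proves (i).

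For (ii), the function $\phi$ of \cite[Theorem 3]{LN} conjugates the rotation by $\theta$ to the restriction of $f$ to its limit set, and $\phi(0)=0$. Hence $x_i=\phi(y_i)$, where $0,y_1,\dots,y_r$ are points of $[0,1)$ which are distinct modulo $\Z+\Z\theta$. For $\mu=1$, the series defining $\phi$ in \cite[Definition 3]{LN} gives
$$
x_i=\frac{\delta}{1-\lambda}-\sigma(\theta,-y_i;\lambda,1),\qquad\hbox{while}\qquad\delta=(1-\lambda)\big(1+\sigma(\theta,0;\lambda,1)\big).
$$
The assertion follows from Theorem \ref{thm3}(iii).

\begin{thebibliography}{99}

\bibitem{AF} B. Adamczewski and C. Faverjon.
{\it Mahler's method in several variables II: applications to base change problems and finite automata}, arXiv:1809.04826.

\bibitem{BKLN} Y. Bugeaud, D. H. Kim, M. Laurent and A. Nogueira.
{\it On the Diophantine nature of the elements of Cantor sets arising in the dynamics of contracted rotations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 22} (2021), 1691--1704.

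\bibitem{BL} Y. Bugeaud and M. Laurent.
{\it Transcendence and continued fraction expansion of values of Hecke--Mahler series}, Acta Arith. {\bf 209} (2023), 59--90.

\bibitem{CZ} P. Corvaja and U. Zannier.
{\it Some new applications of the subspace theorem}, Compositio Math. {\bf 131} (2002), 319--340.

\bibitem{Ev} J.-H. Evertse.
{\it On sums of $S$-units and linear recurrences}, Compositio Math. {\bf 53} (1984), 225--244.

\bibitem{EG} J.-H. Evertse and K. Gy\H{o}ry.
{\it Unit Equations in Diophantine Number Theory}, Cambridge University Press (2015).

\bibitem{Ku} K. K. Kubota.
{\it On the algebraic independence of holomorphic solutions of certain functional equations and their values}, Math. Ann. {\bf 227} (1977), 9--50.

\bibitem{LN} M. Laurent and A. Nogueira.
{\it Dynamics of 2-interval piecewise affine maps and Hecke--Mahler series}, arXiv:1907.08655.

\bibitem{LvdP} J. H. Loxton and A. J. van der Poorten.
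{\it Arithmetic properties of certain functions in several variables III}, Bull. Austral. Math. Soc. {\bf 16} (1977), 15--47.

\bibitem{LOW1} F. Luca, J. Ouaknine and J. Worrell.
{\it On the transcendence of a series related to Sturmian words}, arXiv:2204.08268.

\bibitem{LOW2} F. Luca, J. Ouaknine and J. Worrell.
{\it Transcendence of Sturmian numbers over an algebraic base}, arXiv:2308.13657.

\bibitem{Mah} K. Mahler.
{\it Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. {\bf 101} (1929), 342--366.

\bibitem{Mas} D. W. Masser.
{\it Algebraic independence properties of the Hecke--Mahler series}, Quart. J. Math. Oxford (2) {\bf 50} (1999), 207--230.

\bibitem{Ng} Q.-K. Nguyen.
{\it Transcendence and measures via the refined Diophantine exponent}, arXiv:2605.30606.

\bibitem{Ni} K. Nishioka.
{\it Evertse theorem in algebraic independence}, Arch. Math. {\bf 53} (1989), 159--170.

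\bibitem{Pe} F. Pellarin.
{\it On the arithmetic properties of complex values of Hecke--Mahler series I, II}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 5} (2006).

\bibitem{Sc} K. Schmidt.
{\it On periodic expansions of Pisot numbers and Salem numbers}, Bull. London Math. Soc. {\bf 12} (1980), 269--278.

\bibitem{SS} J. Seo and W. Steiner.
{\it Transcendence of dendric beta-expansions with pure discrete spectrum}, arXiv:2610.00856.

\end{thebibliography}
\end{document}
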